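\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Lim}{Lim}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Algebras of holomorphic functions in one and two variables]{Banach algebras of bounded holomorphic functions on separable Banach spaces are algebras of one and two variables}
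\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $V$ be a domain in a separable complex Banach space. We prove that $\Ho^\infty(V)$ is isometrically isomorphic, by composition with a holomorphic map, to $\Ho^\infty(\Omega)$ for a domain $\Omega\subset\C^2$, and also to $\Ho^\infty(R)$ for a Riemann surface $R$. For $\D^2\times V$ the domain $\Omega$ can be taken bounded. In particular, the algebras of all polydiscs of dimension at least two, and the algebra of bounded Dirichlet series, are algebras of bounded Runge domains in $\C^2$. Every separable Banach space is $1$-complemented in the canonical predual of the algebra of such a domain. As an application, we construct a bounded pseudoconvex domain in $\C^2$ which is Carath\'eodory complete but not finitely compact. We also answer, in $\C^2$, questions on the Carath\'eodory topology and on Carath\'eodory hyperbolicity.
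\end{abstract}
\maketitle

\section{Introduction}

All Banach spaces in this paper are complex. We write $B_E$ for the open unit ball of a Banach space $E$ and $\D$ for the open unit disc. A \emph{domain} is a nonempty connected open set, and Riemann surfaces are connected. If $X$ is a domain in a Banach space or a Riemann surface, then $\Ho^\infty(X;F)$ is the space of bounded holomorphic maps from $X$ to a Banach space $F$, with the supremum norm, and $\Ho^\infty(X)=\Ho^\infty(X;\C)$. The closed linear span $G^\infty(X)$ of the point evaluations $\delta_x$ is a predual of $\Ho^\infty(X)$, and
\[
\Ho^\infty(X;F)=\Lin(G^\infty(X),F)
\]
isometrically. This is the linearization theorem of J.~Mujica \cite{Mujica}, whose proof applies to Riemann surfaces as well.

Our starting point is the paper \cite{Jung} of M.~Jung. It shows that $\Ho^\infty(B_E)$ has the Daugavet property and that $G^\infty(B_E)$ fails the Radon--Nikod\'ym property, and so carries to infinite dimensions a theorem of P.~Wojtaszczyk \cite{Wo} on domains in $\C^N$. Results of this kind raise a basic question. Which features of the algebra $\Ho^\infty(B_E)$, of its spectrum and of its predual are really infinite-dimensional? We show that, for separable $E$, none of them is.

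Let us call a holomorphic map $\Psi:X\to Y$ an \emph{$\Ho^\infty$-equivalence} if $g\mapsto g\circ\Psi$ is an isometric isomorphism of $\Ho^\infty(Y)$ onto $\Ho^\infty(X)$. For every domain $V$ in a separable Banach space we construct
\begin{enumerate}[label=(\Alph*)]
\item an $\Ho^\infty$-equivalence $\Omega\to V$, where $\Omega$ is a domain in $\C^2$;
\item an $\Ho^\infty$-equivalence $\Omega\to\D^2\times V$, where $\Omega$ is a bounded domain in $\C^2$;
\item an $\Ho^\infty$-equivalence $R\to V$, where $R$ is a Riemann surface.
\end{enumerate}
If $V$ is convex, the domains in (A) and (B) are pseudoconvex and Runge. Thus, for separable $E$, the algebra $\Ho^\infty(B_E)$ is itself one of the algebras considered by Wojtaszczyk. Conversely, whatever can happen for $\Ho^\infty(B_E)$ already happens on a Riemann surface and on a domain of holomorphy in $\C^2$. Domains in $\C$ do not suffice (see Remark \ref{rem:sharp}).

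This transfer settles a long-standing problem on the Carath\'eodory distance. M.~A.~Selby \cite{Selby} and N.~Sibony \cite{Sibony} proved that a plane domain which is complete for this distance is \emph{finitely compact}, that is, its balls are relatively compact. Whether the same holds in $\C^n$ is a well-known question; see \cite{JP,JP2}. M.~Jarnicki, P.~Pflug and J.-P.~Vigu\'e \cite{JPV2} gave a counterexample among singular complex spaces. To the best of our knowledge, the question has remained open for domains and for manifolds. The ball of $c_0$ is complete and not finitely compact, and we pass both properties to a bounded domain in $\C^2$.

It is an old idea that the bounded functions on a small set may be forced to come from a larger one. It underlies Cole's Riemann surface with a corona \cite[Chapter 4]{Gamelin}, Sibony's pseudoconvex subdomain of the bidisc whose bounded holomorphic functions all extend to the bidisc \cite{Sibony}, and Hayashi's Riemann surface which is not open in its spectrum \cite{Hayashi} (see also \cite{GH}). J.-P.~Demailly \cite{Demailly} proved that holomorphic functions of polynomial growth on the curve $e^x+e^y=1$ are polynomials. F.~L\'arusson \cite{Larusson} extended bounded functions from certain curves in the Euclidean ball to functions in weighted Bergman spaces of the ball. Discs glued at points are used in \cite{JPV2}. The finite-dimensional cases of (C) continue this line of work, and we claim no priority for particular instances of them. We know of no earlier version of (A) or (B), nor of (C) in infinite dimensions.

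The paper is organized as follows. In Section \ref{sec:grids} we find a countable union of curves, called a grid, which has the same bounded holomorphic functions as the ambient domain (see Proposition \ref{prop:grid}). In Section \ref{sec:domains} we show that the graph of a holomorphic map of two variables can be made to follow any finite part of a grid. Then (A) and (B) hold for a generic map, in the sense of Baire (see Theorem \ref{thm:main}). In Section \ref{sec:surfaces} we smooth the crossings of the grid and prove (C) (see Theorem \ref{thm:surface}). Section \ref{sec:predual} contains consequences for the algebras and their preduals. In Section \ref{sec:car} we give the complete domain which is not finitely compact (see Theorem \ref{thm:complete}) and two further examples (see Theorem \ref{thm:hyperbolic}).

\section{Bounded holomorphic functions on grids}\label{sec:grids}

In Sections \ref{sec:grids}--\ref{sec:surfaces}, $E$ is a separable Banach space, $V\subset E$ is a domain, and
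\[
D=\{\lambda\in\C:|\lambda|<\rho\}\quad(0<\rho\leq\infty),\qquad U=D\times D\times V .
\]
If $\rho=\infty$, then $\Ho^\infty(U)=\Ho^\infty(V)$ by Liouville's theorem.

We fix a free ultrafilter on $\N$ and write $\Lim$ for limits along it. By the Cauchy estimates, a bounded sequence $(g_j)$ in $\Ho^\infty(U)$ is uniformly Lipschitz near every compact set. Hence the pointwise limit $g=\Lim_j g_j$ is holomorphic, the convergence is uniform on compact sets, and $\Lim_j g_j(u_j)=g(u)$ whenever $u_j\to u\in U$. We use these facts, and their analogues on other domains, without further mention. We refer to \cite{MujicaBook} for background.

Fix $0<r<\rho$ and put $A=\{\lambda:r<|\lambda|<\rho\}$. A \emph{horizontal curve} $(\beta,O,\gamma)$ is a set
\[
\{(\lambda,\beta,\gamma(\lambda)):\lambda\in O\}\subset U,
\]
where $\beta\in D$, the set $O\subset D$ is open, and $\gamma:O\to V$ is holomorphic. We call $\beta$ its \emph{height}. A \emph{vertical disc} $(\alpha,v)$ is a set $\{\alpha\}\times D\times\{v\}$ with $(\alpha,v)\in A\times V$. We call $\alpha$ its \emph{abscissa}.

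An \emph{$r$-grid} $\Gamma$ is an at most countable union of horizontal curves with distinct heights and of vertical discs with distinct abscissae. It is \emph{finite} if there are finitely many of each. We write $\Ho^\infty(\Gamma)$ for the space of bounded functions on $\Gamma$ which are holomorphic on each of these curves and discs, with the supremum norm.

\begin{proposition}\label{prop:grid}
Suppose we are given at most countably many horizontal curves $(\beta,O,\gamma)$ with distinct heights $|\beta|\leq r$, such that each $O$ is connected and meets $A$. Then we can add vertical discs, and horizontal curves with $|\beta|>r$ and $\gamma$ affine, to obtain an $r$-grid $\Gamma$ for which the restriction map $\Ho^\infty(U)\to\Ho^\infty(\Gamma)$ is an isometric isomorphism.
\end{proposition}

\begin{proof}
Choose a dense sequence $(\alpha_n,v_n)$ in $\C\times E$ with the following properties.
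\begin{itemize}
\item It contains $(1,0)$.
\item For each given curve, it contains the points $(\alpha,\gamma(\alpha))$ for a dense set of $\alpha\in O\cap A$.
\item The numbers $\alpha_n$ are linearly independent over $\mathbb{Q}[i]$.
\end{itemize}
This can be done by induction, since at each step only countably many values of $\alpha_n$ are excluded. Let $P$ be the $\mathbb{Q}[i]$-linear span of this sequence. It is countable and dense, and the first coordinate is injective on it. Put $W=A\times V$.

The vertical discs of $\Gamma$ are those given by the points of $P\cap W$. Let $\Lambda$ be the countable family of complex lines $p+\C p'$ with $p,p'\in P$ and $p'\neq0$. Each $\ell\in\Lambda$ is the graph of an affine map $\gamma_\ell:\C\to E$, and $\ell\cap P$ is dense in $\ell$. Let $O_\ell$ be the union of the components of $D\cap\gamma_\ell^{-1}(V)$ which meet $A$. Choose pairwise disjoint countable dense sets $B_\ell\subset A$, and add the horizontal curves $(\beta,O_\ell,\gamma_\ell)$ for all $\ell\in\Lambda$ with $O_\ell\neq\emptyset$ and all $\beta\in B_\ell$. This defines $\Gamma$.

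The vertical discs are dense in $A\times D\times V$. So the restriction map is isometric, by the maximum principle in the first variable.

To see that it is onto, let $f\in\Ho^\infty(\Gamma)$ with $\|f\|\leq1$. For $p=(\alpha,v)\in P\cap W$ put $h_p=f(\alpha,\cdot,v)\in\Ho^\infty(D)$. We first note the following.
\begin{equation}\label{eq:line}
\parbox{0.8\textwidth}{For $\ell\in\Lambda$ and $\beta\in A$ there is a function in the closed unit ball of $\Ho^\infty(O_\ell)$ which takes the value $h_p(\beta)$ at $\alpha$ for every $p=(\alpha,v)\in\ell\cap P\cap W$.}
\end{equation}
For $\beta\in B_\ell$ this function is the restriction of $f$ to a horizontal curve. The general case follows by Montel's theorem and the continuity of each $h_p$.

Suppose that the ball of center $p_0$ and radius $4\delta$ lies in $W$, and let $p\neq p'$ be points of $P$ within $\delta$ of $p_0$. The line through them belongs to $\Lambda$. It contains a disc in $W$ of center $p$ and radius $3\delta$. By \eqref{eq:line} and the Schwarz lemma,
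\[
|h_p(\beta)-h_{p'}(\beta)|\leq\frac{2}{3\delta}\,\|p-p'\|
\]
for $\beta\in A$, and so for all $\beta\in D$ by the maximum principle. Thus $p\mapsto h_p$ extends to a continuous map from $W$ to the closed unit ball of $\Ho^\infty(D)$.

Let $\beta\in A$. By \eqref{eq:line}, the function $p\mapsto h_p(\beta)$ is holomorphic on $\ell\cap W$ for every $\ell\in\Lambda$. By approximation, the same holds for every complex line $\ell$. Hence this function is holomorphic on $W$. The Cauchy formula in $\beta$, over circles in $A$, now shows that
\[
g(\alpha,\beta,v)=h_{(\alpha,v)}(\beta)
\]
is holomorphic on $A\times D\times V$.

The coefficients of the Laurent expansion of $g$ in $\alpha$ are holomorphic on $D\times V$. Since $(1,0)\in P$, the line $\ell=\C\times\{v\}$ belongs to $\Lambda$ for a dense set of $v\in V$, and for such a line $O_\ell=D$. By \eqref{eq:line}, $g(\cdot,\beta,v)$ extends to $D$ for these $v$ and all $\beta\in A$. So the coefficients of negative index vanish identically, and $g$ extends to an element of $\Ho^\infty(U)$.

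By construction $g=f$ on the vertical discs. On each horizontal curve $(\beta,O,\gamma)$ of $\Gamma$, the functions $g$ and $f$ therefore agree at a dense set of parameters in $O\cap A$. Every component of $O$ meets $A$, so they agree on the whole curve.
\end{proof}

The grid will be used through its finite parts. Enumerate its curves and its discs, and let $\Gamma_n$ be the union of the first $n$ of each.

\begin{cor}\label{cor:limit}
If $f_n\in\Ho^\infty(\Gamma_n)$ and $\sup_n\|f_n\|<\infty$, then there is a unique $g\in\Ho^\infty(U)$ with $g=\Lim_n f_n$ on $\Gamma$. Moreover, $\|g\|\leq\Lim_n\|f_n\|$.
\end{cor}

\begin{proof}
The function $\Lim_n f_n$ is defined on all of $\Gamma$ and belongs to $\Ho^\infty(\Gamma)$.
\end{proof}

\section{Realization on domains in \texorpdfstring{$\C^2$}{C2}}\label{sec:domains}

Let $Z\subset D\setminus\{0\}$ be a finite set, and let $\psi_0:D\setminus Z\to E$ be a holomorphic map such that
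\begin{equation}\label{eq:axis}
\parbox{0.8\textwidth}{$\psi_0(0)\in V$, and the supremum of $|\lambda|$ on the component of $\psi_0^{-1}(V)$ containing $0$ is $\rho$.}
\end{equation}
For statements (A) and (B) one may take $Z=\emptyset$ and $\psi_0$ constant. The general case is needed in Section \ref{sec:car}.

Let $\X$ be the Fr\'echet space of pairs $\omega=(b,\theta)$ of holomorphic maps $b:D\to\C$ and $\theta:D^2\to E$, with the seminorms
\[
\|\omega\|_r=\sup\{|b(z_2)|+\|\theta(z)\|:|z_1|,|z_2|\leq r\}\qquad(0<r<\rho).
\]
For $\omega\in\X$ and $z\in(D\setminus Z)\times D$ put
\begin{equation}\label{eq:psi}
\psi_\omega(z)=e^{z_2b(z_2)}\psi_0(z_1)+z_2\theta(z),\qquad\Psi_\omega(z)=(z,\psi_\omega(z)).
\end{equation}
Note that $\psi_\omega(\cdot,0)=\psi_0$. Let $\Omega_\omega$ be the component of $\psi_\omega^{-1}(V)$ which contains the origin.

\begin{theorem}\label{thm:main}
For all $\omega$ in a residual subset of $\X$, the map $\Psi_\omega:\Omega_\omega\to U$ is an $\Ho^\infty$-equivalence.
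\end{theorem}

We want the graph of $\psi_\omega$ to follow a finite grid. The obstacle is that a horizontal curve and a vertical disc which are disjoint in $U$ may have crossing projections in $\C^2$. The next lemma overcomes this. It replaces each vertical disc by a nearby rational curve with a pole at every unwanted crossing.

\begin{lemma}\label{lem:realize}
Let $\omega\in\X$ and let $0<r<\rho$ satisfy $Z\subset r\D$. Let $\Gamma$ be a finite $r$-grid with horizontal curves $(\beta_i,O_i,\gamma_i)$ and vertical discs $(\alpha_k,v_k)$. Suppose that $0$ is one of the heights, that $\gamma_i=\psi_\omega(\cdot,\beta_i)|_{O_i}$ if $|\beta_i|\leq r$, and that $\gamma_i$ is affine otherwise. Let $S_k$ be the set of heights of the curves which do not meet the $k$-th disc.

Then there are nonempty open sets $\mathcal{W}_j\subset\X$ and rational functions $a_{k,j}$ such that, for every choice of $\omega_j\in\mathcal{W}_j$, the following hold as $j\to\infty$.
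\begin{enumerate}[label=(\roman*)]
\item $\|\omega_j-\omega\|_r\to0$.
\item $\psi_{\omega_j}(\cdot,\beta_i)\to\gamma_i$ locally uniformly on $O_i\setminus Z$.
\item $a_{k,j}(\lambda)\to\alpha_k$ and $\psi_{\omega_j}(a_{k,j}(\lambda),\lambda)\to v_k$ locally uniformly on $D\setminus S_k$.
\item $a_{k,j}(\beta_i)=\alpha_k$ whenever $\beta_i\notin S_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat large $j$. Fix such a $j$ and write $\omega=(b,\theta)$.

\emph{Step 1: the horizontal curves.} Let $\pi$ be an $E$-valued polynomial, independent of $j$, with $\pi(\alpha_k)=\psi_0(\alpha_k)$ for all $k$. For $|\beta_i|>r$, let $L_i$ be a polynomial which is $1$ at $\beta_i$ and $0$ at the other heights. Multiplying it by a high power of $\lambda/\beta_i$, we can make it as small as we like on $r\overline\D$. Define $\omega'=(b',\theta')$ by
\begin{align*}
b'(z_2)&=b(z_2)+\sum_{|\beta_i|>r}L_i(z_2)\Big(-\frac{j}{\beta_i}-b(\beta_i)\Big),\\
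\theta'(z)&=\theta(z)+\sum_{|\beta_i|>r}L_i(z_2)\Big(\frac{\gamma_i(z_1)-e^{-j}\pi(z_1)}{\beta_i}-\theta(z_1,\beta_i)\Big),
\end{align*}
with the $L_i$ so small that $\|\omega'-\omega\|_r<1/j$. Then
\begin{equation}\label{eq:horizontal}
\psi_{\omega'}(\cdot,\beta_i)=
\begin{cases}
\psi_\omega(\cdot,\beta_i)&\text{if }|\beta_i|\leq r,\\
\gamma_i+e^{-j}(\psi_0-\pi)&\text{if }|\beta_i|>r.
\end{cases}
\end{equation}
In particular, $\psi_{\omega'}(\alpha_k,\beta_i)=v_k$ whenever $\beta_i\notin S_k$.

\emph{Step 2: the vertical discs.} Put
\[
p_k(\lambda)=\prod_{\beta_i\notin S_k}(\lambda-\beta_i),\qquad q_k(\lambda)=\prod_{\beta_i\in S_k}(\lambda-\beta_i),\qquad Q=p_kq_k .
\]
The polynomial $Q$ does not depend on $k$, and $Q(0)=0$. Take radii $\rho_j<\rho$ increasing to $\rho$. Let $K_k$ be the closed disc $\rho_j\overline\D$ with the open discs of radius $1/j$ about the points of $S_k$ removed. Choose pairwise disjoint closed discs $\Delta_k\subset A$, centered at $\alpha_k$, of radius at most $1/j$. Let
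\[
a_k=a_{k,j}=\alpha_k+\eta\,\frac{p_k}{q_k},
\]
where $\eta>0$ is so small that $a_k(K_k)$ lies in the interior of $\Delta_k$ for every $k$. Then (iv) holds.

The map $e_k(\lambda)=v_k-\psi_{\omega'}(a_k(\lambda),\lambda)$ is holomorphic near $K_k$ and vanishes at the zeros of $p_k$. So $e_k/Q$ is holomorphic near $K_k$. By Runge's theorem, whose usual proof applies to $E$-valued maps, $e_k/Q$ is a uniform limit on $K_k$ of $E$-valued polynomials in $\lambda$ and $1/q_k(\lambda)$. Since $p_k$ and $q_k$ are coprime, there are polynomials $x,y$ with $xp_k+yq_k=1$. Thus
\[
\frac1{q_k(\lambda)}=x(\lambda)\,\frac{a_k(\lambda)-\alpha_k}{\eta}+y(\lambda)
\]
is a polynomial in $a_k(\lambda)$ and $\lambda$. Hence there is an $E$-valued polynomial $m_k$ on $\C^2$ with
\[
\|Q(\lambda)\,m_k(a_k(\lambda),\lambda)-e_k(\lambda)\|<1/j\qquad(\lambda\in K_k).
\]

By Runge's theorem again, there are polynomials $\chi_k$ of one variable which are as close as we like to $1$ on $\Delta_k$, and to $0$ on $r\overline\D$ and on the other discs $\Delta_l$. Put
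\[
\omega''=\Big(b',\ \theta'(z)+\frac{Q(z_2)}{z_2}\sum_k\chi_k(z_1)m_k(z)\Big),
\]
so that $\psi_{\omega''}=\psi_{\omega'}+Q(z_2)\sum_k\chi_k(z_1)m_k(z)$. Then \eqref{eq:horizontal} also holds for $\omega''$. If the approximation by the $\chi_k$ is good enough, we have $\|\omega''-\omega\|_r<2/j$ and
\[
\|\psi_{\omega''}(a_k(\lambda),\lambda)-v_k\|<2/j\qquad(\lambda\in K_k).
\]

Finally, let $C_j$ be the union of the sets $\{(a_k(\lambda),\lambda):\lambda\in K_k\}$ and of the $j$-th member of a fixed compact exhaustion of $(D\setminus Z)\times D$. Let $\mathcal{W}_j$ consist of all $\omega_j$ such that $\|\omega_j-\omega''\|_r<1/j$ and $\|\psi_{\omega_j}-\psi_{\omega''}\|<1/j$ on $C_j$. Then (i)--(iii) hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $m\in\N$ and $u\in U$ we define two sets of exceptional parameters.
\begin{itemize}
\item $\omega\in\mathcal{B}_m$ if there is $f\in\Ho^\infty(\Omega_\omega)$ with $\|f\|\leq1$ such that
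\[
\max_{|\nu|\leq m}|\partial^\nu(f-g\circ\Psi_\omega)(0)|\geq1/m
\]
for every $g\in\Ho^\infty(U)$ with $\|g\|\leq1$.
\item $\omega\in\mathcal{C}_{m,u}$ if there is $g\in\Ho^\infty(U)$ with $\|g\|\leq1$ such that
\[
|g(u)|\geq\sup_{\Omega_\omega}|g\circ\Psi_\omega|+1/m .
\]
\end{itemize}
Suppose that $\omega$ belongs to no $\mathcal{B}_m$, and to no $\mathcal{C}_{m,u}$ with $u$ in a fixed countable dense subset of $U$. The second condition shows that $g\mapsto g\circ\Psi_\omega$ is isometric. Given $f\in\Ho^\infty(\Omega_\omega)$ with $\|f\|\leq 1$, the first condition provides a function $g_m$ for each $m$. Put $g=\Lim_m g_m$. Then $f$ and $g\circ\Psi_\omega$ have the same Taylor series at $0$, so they are equal on $\Omega_\omega$. It therefore suffices to show that each exceptional set is nowhere dense.

Assume that one of them, say $\mathcal{B}$, is dense in $\{\omega':\|\omega'-\omega\|_r<\delta\}$ for some $\omega$, $r$ and $\delta>0$. Increasing $r$, we may suppose that $Z\subset r\D$. By \eqref{eq:axis} there is a domain $O$, relatively compact in $\psi_0^{-1}(V)$, which contains $0$ and meets $A$. Choose $0<s<r$ such that $s\overline\D\subset O$ and $\psi_\omega(\overline O\times s\overline\D)\subset V$. Apply Proposition \ref{prop:grid} to the curves
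\begin{equation}\label{eq:roots}
(\beta,O,\psi_\omega(\cdot,\beta)),\qquad\beta=0,\ s/2,\ s/3,\ \dots
\end{equation}
We obtain a grid $\Gamma=\bigcup_n\Gamma_n$, enumerated so that $\Gamma_1$ contains the curve of height $0$.

For each $n$, apply Lemma \ref{lem:realize} to $\Gamma_n$. By (i) and the density of $\mathcal{B}$, we can choose $\omega_{n,j}\in\mathcal{W}_j\cap\mathcal{B}$ for all large $j$. Denote the corresponding objects by $\psi_{n,j}$, $\Psi_{n,j}$ and $\Omega_{n,j}$. For fixed $n$, we have $\psi_{n,j}\to\psi_\omega$ uniformly on $(s\overline\D)^2$. In particular, $(s\D)^2\subset\Omega_{n,j}$ for large $j$.

Let $(f_{n,j})$ be any uniformly bounded family, with $f_{n,j}$ holomorphic on $\psi_{n,j}^{-1}(V)$. Fix $n$. On the horizontal curves and the vertical discs of $\Gamma_n$, respectively, consider the functions
\[
\Lim_j f_{n,j}(\lambda,\beta_i)\quad(\lambda\in O_i\setminus Z),\qquad
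\Lim_j f_{n,j}(a_{k,j}(\lambda),\lambda)\quad(\lambda\in D\setminus S_k).
\]
By (ii) and (iii) they are well defined, bounded and holomorphic. So they extend across the finite sets $Z$ and $S_k$. By (iv) they agree wherever a curve meets a disc. Hence they define $f_n\in\Ho^\infty(\Gamma_n)$. Corollary \ref{cor:limit} gives $g\in\Ho^\infty(U)$, which we call the \emph{limit} of the family. It has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item $\|g\|\leq\Lim_n\Lim_j\|f_{n,j}\|$, and the limit of a product is the product of the limits.
\item If $f_{n,j}=g_{n,j}\circ\Psi_{n,j}$ for a bounded family $(g_{n,j})$ in $\Ho^\infty(U)$, then $g=\Lim_n\Lim_j g_{n,j}$.
\item $\Lim_n\Lim_j f_{n,j}=g\circ\Psi_\omega$ on $(s\D)^2$.
\end{enumerate}
The first is clear. In the second, both sides agree on $\Gamma$ by (ii) and (iii). In the third, both sides are holomorphic, and they agree on the discs $s\D\times\{s/l\}$, $l\geq2$, by \eqref{eq:roots}.

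Suppose that $\mathcal{B}=\mathcal{B}_m$. Let $f_{n,j}$ witness that $\omega_{n,j}\in\mathcal{B}_m$, and extend it by zero to the other components of $\psi_{n,j}^{-1}(V)$. The limit $g$ of this family has norm at most one. By (P3), $f_{n,j}-g\circ\Psi_{n,j}$ tends to $0$ in the iterated limit, locally uniformly on $(s\D)^2$. So do its derivatives at $0$, which is a contradiction.

Suppose that $\mathcal{B}=\mathcal{C}_{m,u}$, with witnesses $g_{n,j}$. The limit of the characteristic functions $\mathbf{1}_{\Omega_{n,j}}$ is an idempotent by (P1), and it is nonzero by (P3). As $U$ is connected, it equals $1$. By (P1) and (P2), the family $\mathbf{1}_{\Omega_{n,j}}\cdot(g_{n,j}\circ\Psi_{n,j})$ has the limit $g=\Lim_n\Lim_j g_{n,j}$, and
\[
\|g\|\leq\Lim_n\Lim_j\,\sup_{\Omega_{n,j}}|g_{n,j}\circ\Psi_{n,j}|\leq|g(u)|-1/m .
\]
This is again a contradiction.
\end{proof}

\begin{cor}\label{cor:domains}
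Let $V$ be a domain in a separable Banach space $E$.
\begin{enumerate}[label=(\alph*)]
\item There are an entire map $\psi:\C^2\to E$ and a component $\Omega$ of $\psi^{-1}(V)$ such that $\psi:\Omega\to V$ is an $\Ho^\infty$-equivalence.
\item There are a holomorphic map $\psi:\D^2\to E$ and a component $\Omega$ of $\psi^{-1}(V)$ such that $z\mapsto(z,\psi(z))$ is an $\Ho^\infty$-equivalence from $\Omega$ to $\D^2\times V$.
\end{enumerate}
If $V$ is convex, then $\Omega$ is pseudoconvex and Runge in both cases.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} with $Z=\emptyset$, with $\psi_0$ constant, and with $\rho=\infty$ or $\rho=1$. Suppose that $V$ is convex. After a translation $0\in V$, and $V=\{\mu<1\}$ for its Minkowski functional $\mu$. Then $\Omega$ is a component of a sublevel set of the continuous plurisubharmonic function $\mu\circ\psi$ on $D^2$. So it is pseudoconvex and Runge \cite[Section 4.3]{Hormander}.
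\end{proof}

\section{Realization on Riemann surfaces}\label{sec:surfaces}

\begin{theorem}\label{thm:surface}
For every domain $V$ in a separable Banach space there are a Riemann surface $R$ and an $\Ho^\infty$-equivalence $\psi:R\to V$.
\end{theorem}

Here the crossings of the grid are opened into thin necks, by the standard plumbing construction. We use three facts.
\begin{itemize}
\item A one-dimensional complex space without compact irreducible components is Stein \cite{GR}.
\item A closed Stein subvariety of a complex manifold has a Stein open neighborhood \cite{Siu}.
\item Holomorphic functions on a closed subvariety of a Stein manifold extend to the manifold (Cartan's theorem, see \cite{GR}).
\end{itemize}

\begin{lemma}\label{lem:graft}
Let $S$ be a noncompact Riemann surface, and let $\phi:S\to V$ be holomorphic with values in a finite-dimensional subspace. Let $G\Subset S$ be a domain, $K\subset G$ compact, $Y\subset V$ finite, and $\eps>0$. Then there are $S'$, $\phi'$ and $G'$ of the same kind, and a holomorphic embedding of $G$ in $G'$, such that the following hold.
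\begin{enumerate}[label=(\roman*)]
\item $\|\phi'-\phi\|<\eps$ on $G$.
\item For every $f\in\Ho^\infty(G')$ with $\|f\|\leq1$ there is $g\in\Ho^\infty(V)$ with $\|g\|\leq1$ and $|f-g\circ\phi'|<\eps$ on $K$.
\item $|g(u)|\leq\sup_{G'}|g\circ\phi'|+\eps$ for all $u\in Y$ and all $g\in\Ho^\infty(V)$ with $\|g\|\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\rho=\infty$ and $r=1$. Identify a coordinate disc in $S\setminus\overline G$ with a disc $O\subset A$. Apply Proposition \ref{prop:grid} to the single curve $(0,O,\phi|_O)$, and enumerate the resulting grid so that this curve lies in $\Gamma_1$.

Fix $n$. Form the disjoint union of $S$, of the parameter sets $O_i$ of the other horizontal curves of $\Gamma_n$, and of one copy of $\C$ for each vertical disc of $\Gamma_n$. Whenever the $i$-th curve meets the $k$-th disc, identify $\alpha_k\in O_i$ with the point $\beta_i$ of the $k$-th copy of $\C$. For the curve of height $0$ we take $O_i=O\subset S$. Heights are distinct, and so are abscissae. Hence we obtain a Stein curve $X_n$ whose singularities are finitely many ordinary double points. The maps $\phi$, $\gamma_i$ and $v_k$ define a holomorphic map $\Phi:X_n\to V$ with values in a finite-dimensional subspace.

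At each double point choose coordinates $\xi$ and $\zeta$, with range $\D$, on the two branches. We take the coordinate neighborhoods of different double points to be disjoint from each other and from $\overline G$. Let $X_n^\circ$ be $X_n$ with all the discs $|\xi|\leq1/2$ and $|\zeta|\leq1/2$ removed. For each double point, glue to $X_n^\circ\times\{|t|<1/4\}$ a copy of
\[
\{(\xi,\zeta)\in\D^2:|\xi\zeta|<1/4\},
\]
along $|\xi|>1/2$ and along $|\zeta|>1/2$, by setting $t=\xi\zeta$. The result is a complex surface with a holomorphic function $t$. The fiber $\{t=0\}$ is $X_n$, and the other fibers are smooth. A compact subset of the regular part of $X_n$ is naturally identified with a subset of each nearby fiber.

By the facts quoted above, $\Phi$ extends to a Stein neighborhood of $X_n$, with values in the same subspace. On a smaller open neighborhood $\mathcal{N}$ it takes values in $V$. Let $\mathcal{N}_j\Subset\mathcal{N}$ be an increasing exhaustion by open sets. For large $j$ put
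\[
T_{n,j}=\mathcal{N}_j\cap\{t=1/j\}.
\]
Let $G_{n,j}$ and $S_{n,j}$ be the components of $T_{n,j}$ and of $\mathcal{N}\cap\{t=1/j\}$ which contain the copy of $G$. Then $G_{n,j}\Subset S_{n,j}$. The surface $S_{n,j}$ is noncompact, since it lies in a Stein manifold. The restriction $\phi_{n,j}$ of $\Phi$ to it satisfies (i) for large $j$.

Let $(f_{n,j})$ be a uniformly bounded family, with $f_{n,j}$ holomorphic on $T_{n,j}$. For fixed $n$, the function $\Lim_j f_{n,j}$ is bounded and holomorphic on the regular part of $X_n$. So it extends to each branch. Its two values at a double point agree. Indeed, for small $c>0$ and large $j$, the annulus
\[
\{\xi\zeta=1/j,\ |\xi|\leq c,\ |\zeta|\leq c\}
\]
lies in $T_{n,j}$, and $f_{n,j}$ has the same mean over its two boundary circles. We thus obtain an element of $\Ho^\infty(\Gamma_n)$. By Corollary \ref{cor:limit}, the family has a limit $g\in\Ho^\infty(U)=\Ho^\infty(V)$.

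Properties (P1) and (P2) hold as before, with $\phi_{n,j}$ in place of $\Psi_{n,j}$. The function $\Lim_n\Lim_j f_{n,j}$ is holomorphic on $S$, and it equals $g\circ\phi$ on $O$. Hence
\begin{equation}\label{eq:root}
\Lim_n\Lim_j f_{n,j}=g\circ\phi\quad\text{on }S.
\end{equation}

Assume that, for all $n$ and all large $j$, the triple $(S_{n,j},\phi_{n,j},G_{n,j})$ fails (ii) or (iii). Then either (ii) fails, or (iii) fails for one fixed $u\in Y$, for almost all $n$ and almost all $j$ with respect to the ultrafilter.

In the first case, extend the witnesses $f_{n,j}$ by zero to $T_{n,j}$. By \eqref{eq:root}, $f_{n,j}-g\circ\phi_{n,j}$ tends to $0$ uniformly on $K$ in the iterated limit. As $\|g\|\leq1$, this is a contradiction.

In the second case, let $g_{n,j}$ be the witnesses and put $g=\Lim_n\Lim_j g_{n,j}$. The limit of the functions $\mathbf{1}_{G_{n,j}}$ is an idempotent, nonzero by \eqref{eq:root}, so it is $1$. Applying (P1) and (P2) to $\mathbf{1}_{G_{n,j}}\cdot(g_{n,j}\circ\phi_{n,j})$ gives $\|g\|\leq|g(u)|-\eps$, which is impossible.
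\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $(u_m)$ be dense in $V$. Start with $S_0=\D$, a constant map $\phi_0$, the domain $G_0=\frac12\D$ and the set $K=\frac14\overline\D$.

Suppose that $(S_m,\phi_m,G_m)$ has been chosen. The set $\phi_m(\overline{G_m})$ is compact in $V$. Pick $0<\delta_m\leq1$ such that, whenever $x\in\phi_m(\overline{G_m})$ and $\|x-y\|\leq\delta_m$, we have $y\in V$ and $|g(x)-g(y)|\leq2^{-m}$ for all $g$ in the unit ball of $\Ho^\infty(V)$. Lemma \ref{lem:graft}, with
\[
Y=\{u_1,\dots,u_{m+1}\},\qquad\eps=2^{-m-1}\min_{l\leq m}\delta_l,
\]
gives $(S_{m+1},\phi_{m+1},G_{m+1})$.

The increasing union $R=\bigcup_m G_m$ is a Riemann surface. The maps $\phi_m$ converge to a holomorphic map $\psi$ with $\|\psi-\phi_m\|\leq\delta_m$ on $G_m$. So $\psi(R)\subset V$.

By (iii), if $\|g\|\leq1$ and $l\leq m$, then $|g(u_l)|\leq\sup_R|g\circ\psi|+2^{1-m}$. Hence $g\mapsto g\circ\psi$ is isometric. If $f\in\Ho^\infty(R)$ and $\|f\|\leq1$, then (ii) gives functions $g_m$ in the unit ball with $|f-g_m\circ\psi|\leq2^{1-m}$ on $K$. For $g=\Lim_m g_m$ we get $f=g\circ\psi$ on $K$, and therefore on $R$.
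\end{proof}

\section{Consequences for the algebras and their preduals}\label{sec:predual}

An $\Ho^\infty$-equivalence identifies more than the scalar algebras.

\begin{proposition}\label{prop:predual}
Let $\Psi:X\to Y$ be an $\Ho^\infty$-equivalence. Then $\delta_x\mapsto\delta_{\Psi(x)}$ extends to an isometry of $G^\infty(X)$ onto $G^\infty(Y)$. For every Banach space $F$, composition with $\Psi$ is an isometry of $\Ho^\infty(Y;F)$ onto $\Ho^\infty(X;F)$.
\end{proposition}

\begin{proof}
The formula defines a contraction whose adjoint is $g\mapsto g\circ\Psi$. This adjoint is a surjective isometry, so the contraction is one too. The second assertion follows by linearization.
\end{proof}

The set $\D^2\times B_E$ is the unit ball of $\C^2\oplus_\infty E$. So Corollary \ref{cor:domains}(b) applies to every polydisc $\D^N$ with $N\geq2$. It also applies to $B_{c_0}$, whose algebra is that of the bounded Dirichlet series on the right half-plane \cite[Chapter 3]{DGMS}. All of these algebras are therefore algebras of bounded Runge domains in $\C^2$.

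\begin{cor}\label{cor:complemented}
Let $E$ be a separable Banach space. There is $X$, which may be taken to be either a Riemann surface or a bounded pseudoconvex Runge domain in $\C^2$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $E$ is isometric to a $1$-complemented subspace of $G^\infty(X)$.
\item If $\dim E=\infty$, then for every $x\in X$ the ideal $\{f\in\Ho^\infty(X):f(x)=0\}$ is not finitely generated.
\end{enumerate}
\end{cor}

\begin{proof}
Take an $\Ho^\infty$-equivalence $\Psi$ from $X$ to the unit ball of $E_1=\C^2\oplus_\infty E$. The space $E_1$ is $1$-complemented in $G^\infty(B_{E_1})$ by \cite[Proposition 2.3]{Mujica}. So (a) follows from Proposition \ref{prop:predual}.

For (b), suppose that the ideal of the point $\Psi(x)$ in $\Ho^\infty(B_{E_1})$ has finitely many generators. Then the differentials at $\Psi(x)$ of its elements span a finite-dimensional space. But they fill $E_1^*$.
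\end{proof}

By Enflo's theorem \cite{Enflo}, it follows that $G^\infty(X)$ can fail the approximation property for a Riemann surface and for a bounded Runge domain in $\C^2$. This should be compared with the positive results of Mujica for bounded balanced domains \cite{Mujica} and with those of A.~Brudnyi \cite{Brudnyi}.

\begin{remark}\label{rem:sharp}
Separability is necessary for (A)--(C) when $V=B_E$, because $G^\infty(X)$ is separable and $E$ embeds in $G^\infty(B_E)$.

Moreover, if $\dim E\geq2$, there is no $\Ho^\infty$-equivalence $\psi:\Omega\to B_E$ with $\Omega\subset\C$. Suppose there were, and fix $p\in\Omega$. Let $l_1,l_2$ be continuous affine functions which vanish at $\psi(p)$ and have independent linear parts. Then $l_i\circ\psi=(z-p)\,g_i\circ\psi$ for some $g_i\in\Ho^\infty(B_E)$, and so $l_1g_2=l_2g_1$. Thus $g_1=l_1h$ near $\psi(p)$, with $h$ holomorphic. This gives $(l_1\circ\psi)(1-(z-p)\,h\circ\psi)=0$ near $p$. Hence $l_1\circ\psi=0$, which contradicts injectivity.

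In the bounded case (B) our proof needs the factor $\D^2$. We do not know for which other domains a bounded realization exists.
\end{remark}

\section{On the Carath\'eodory distance}\label{sec:car}

Recall that the Carath\'eodory pseudodistance and the Carath\'eodory--Reiffen pseudometric of a domain $X$ are
\[
c_X(p,q)=\sup_f\tanh^{-1}|f(q)|,\qquad\gamma_X(p;\xi)=\sup_f|df(p)\xi|,
\]
where $f$ ranges over the holomorphic maps $X\to\D$ with $f(p)=0$. The domain is \emph{$c$-hyperbolic} if $c_X$ is a distance, and \emph{$\gamma$-hyperbolic} if $\gamma_X(p;\xi)>0$ for all $p$ and all $\xi\neq0$. A $c$-hyperbolic domain is \emph{$c$-complete} if every $c_X$-Cauchy sequence converges in $X$, in the usual topology. It is \emph{$c$-finitely compact} if its $c_X$-balls are relatively compact in $X$.

For an $\Ho^\infty$-equivalence $\Psi:X\to Y$, the definitions give
\begin{equation}\label{eq:car}
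c_X(p,q)=c_Y(\Psi(p),\Psi(q)),\qquad\gamma_X(p;\xi)=\gamma_Y(\Psi(p);d\Psi(p)\xi).
\end{equation}
For the unit ball $B$ of a Banach space we have $c_B(0,x)=\tanh^{-1}\|x\|$ and $c_B(x,y)\geq\|x-y\|/2$. So $B$ is $c$-complete. Also, $c_B$ induces the norm topology and $B$ is $\gamma$-hyperbolic.

It follows from \eqref{eq:car} that the domain of Corollary \ref{cor:domains}(b) is $c$-finitely compact when $V$ is a unit ball. Thus the algebra does not determine the dimension, even among bounded $c$-finitely compact domains. Allowing $\psi_0$ a singularity, we can keep completeness and lose finite compactness.

\begin{theorem}\label{thm:complete}
There is a bounded pseudoconvex domain in $\C^2$ which is $c$-complete but not $c$-finitely compact.
\end{theorem}

\begin{proof}
Let $E=c_0(\mathbb{Z})$ and $V=B_E$. Consider the entire map
\[
\sigma:\C\to E,\qquad\sigma(t)=\tfrac12\big(e^{-(t-n)^2}\big)_{n\in\mathbb{Z}} .
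\]
For real $t$ we have $\|\sigma(t)\|\leq1/2$. For all $t$ we have $\|\sigma(t)\|\geq\frac12e^{(\operatorname{Im}t)^2-1/4}$.

We claim that $\sigma(t_l)$ never converges in norm when $|t_l|\to\infty$. If it did, the lower bound would make $\operatorname{Im}t_l$ bounded. Then $|\operatorname{Re}t_l|\to\infty$, and every coordinate of $\sigma(t_l)$ would tend to $0$. This contradicts the same lower bound.

Apply Theorem \ref{thm:main} with $\rho=1$, $Z=\{1/2\}$ and
\[
\psi_0(\lambda)=\sigma\Big(\frac1{1/2-\lambda}\Big).
\]
Condition \eqref{eq:axis} holds, since $\|\psi_0\|\leq1/2$ on the interval $(-1,1/2)$. We obtain $\omega=(b,\theta)$ and an $\Ho^\infty$-equivalence $\Psi=\Psi_\omega$ from $\Omega=\Omega_\omega$ to $U=\D^2\times V$, which is the unit ball of $\C^2\oplus_\infty E$. The domain $\Omega$ is a component of $\{\|\psi_\omega\|<1\}$ in $(\D\setminus Z)\times\D$. So it is bounded and pseudoconvex.

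Let $(z^l)$ be a $c_\Omega$-Cauchy sequence. By \eqref{eq:car}, $\Psi(z^l)$ converges in norm to a point $(z,v)\in U$. Since $b$ and $\theta$ are continuous on $\D$ and $\D^2$, formula \eqref{eq:psi} shows that $\psi_0(z^l_1)$ converges in norm. By the claim, $z_1\neq1/2$. Hence $\psi_\omega(z)=v\in V$. So $z$ lies in the open set $\psi_\omega^{-1}(V)$ and in the closure of its component $\Omega$. Therefore $z\in\Omega$, and $\Omega$ is $c$-complete.

On the other hand, the points $(\lambda,0)$ with $0\leq\lambda<1/2$ belong to $\Omega$, and $\|\Psi(\lambda,0)\|\leq1/2$. By \eqref{eq:car} they form a $c_\Omega$-bounded set. They accumulate at $(1/2,0)\notin\Omega$.
\end{proof}

For $n\geq3$, there are $c$-hyperbolic domains in $\C^n$ whose Carath\'eodory topology differs from the Euclidean one \cite{JPV1}. The case $n=2$, and the relation between the two notions of hyperbolicity, are among the questions discussed in \cite{JP,JP2}.

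\begin{theorem}\label{thm:hyperbolic}
There are pseudoconvex Runge domains $\Omega_1,\Omega_2\subset\C^2$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\Omega_1$ is $c$-hyperbolic but not $\gamma$-hyperbolic, and $c_{\Omega_1}$ does not induce the Euclidean topology.
\item $\Omega_2$ is $\gamma$-hyperbolic but not $c$-hyperbolic.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $E=c_0$ with unit vectors $(\mathbf{e}_n)$, and let $V=B_E$, $\rho=\infty$ and $Z=\emptyset$. Suppose that $\psi_0$ has only finitely many nonzero coordinates. We claim that if $\psi_0$ is injective, then so is $\psi_\omega$ for a residual set of $\omega$. Likewise, if $\psi_0$ is an immersion, then so is $\psi_\omega$ for a residual set of $\omega$.

Both properties define $G_\delta$ subsets of $\X$, so it is enough to prove density. The pairs $(b,\theta)$ in which $\theta$ has finitely many nonzero coordinates are dense. Add $\eps(\mathbf{e}_N+z_1\mathbf{e}_{N+1})$ to such a $\theta$, with $N$ large. Then $\eps z_2$ and $\eps z_1z_2$ are coordinates of $\psi_\omega$. These coordinates separate all pairs of points except pairs on the axis $z_2=0$. Their differentials separate all tangent vectors except those tangent to this axis. Since $\psi_\omega=\psi_0$ on the axis, the claim follows.

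For (a), put $x=e^{i\lambda}-1$ and $y=e^{i\sqrt2\lambda}-1$, and let
\[
\psi_0(\lambda)=\tfrac1{16}(x^2,x^3,y^2,y^3,0,0,\dots).
\]
This map is injective and has norm at most $1/2$ on the real line, so \eqref{eq:axis} holds. By the claim and Theorem \ref{thm:main}, there is an injective $\Ho^\infty$-equivalence $\psi_\omega:\Omega_1\to V$, where $\Omega_1=\Omega_\omega$ contains $\mathbb{R}\times\{0\}$. By \eqref{eq:car}, $\Omega_1$ is $c$-hyperbolic. It is not $\gamma$-hyperbolic, because $\psi_0'(0)=0$. Finally, choose integers $n_l\to\infty$ such that the distance from $n_l\sqrt2$ to $\mathbb{Z}$ tends to $0$. Then $\psi_0(2\pi n_l)\to\psi_0(0)$. So the points $(2\pi n_l,0)$ converge to the origin with respect to $c_{\Omega_1}$.

For (b), let $\psi_0(\lambda)=\frac12e^{i\lambda}\mathbf{e}_1$. In the same way we get an $\Ho^\infty$-equivalence $\psi_\omega:\Omega_2\to V$ which is an immersion. So $\Omega_2$ is $\gamma$-hyperbolic. It contains $(0,0)$ and $(2\pi,0)$, and these points have the same image. So it is not $c$-hyperbolic.

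Both domains are pseudoconvex and Runge, as in Corollary \ref{cor:domains}.
\end{proof}

\end{document}
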